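\documentclass{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hyp}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Large solutions in an open waveguide]{Modified scattering for large solutions of the cubic Schr\"odinger equation in an open waveguide}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing cubic Schr\"odinger equation on $\R_x\times\R^2_y$ with a potential $V(y)$ that has exactly one bound state and no threshold resonance. We prove asymptotic completeness with no restriction on the size of the data. Every solution with $\langle(x,y)\rangle u_0\in H^1$ splits, in the energy norm, into a free three-dimensional wave and a guided wave which follows the modified scattering law of the cubic NLS on the line. Both components decay in $L^4$ at their linear rates. The proof combines a normal form correction of the pseudoconformal energy, a hole-filling argument and wave packet testing.
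\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the defocusing cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{eq:main}
\left(i\partial_t+\partial_x^2+\Delta_y-V(y)\right)u=|u|^2u,\qquad u(0)=u_0,
\end{equation}
where $z=(x,y)\in\R\times\R^2$ and $V$ is a real Schwartz function of $y$ alone. The equation is globally well-posed in $H^1(\R^3)$, and it conserves the mass and the energy
\[
M(u)=\int|u|^2\,dz,\qquad E(u)=\int|\nabla u|^2+V|u|^2+\tfrac12|u|^4\,dz .
\]
An attractive potential of this form is an open waveguide: a wave may travel along the $x$ axis, or it may escape in the transverse directions. We consider guides that carry a single mode.

\begin{hyp}\label{hyp}
The operator $H=-\Delta_y+V$ on $L^2(\R^2)$ has exactly one negative eigenvalue $-\omega$. Zero is a regular point of its spectrum, that is \cite{JN}, the equation $Hf=0$ has no nonzero bounded solution.
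\end{hyp}

For example, let $V=-\lambda V_0$ with $0\le V_0\not\equiv0$. There is a bound state for every $\lambda>0$ \cite{Si}. By the Birman--Schwinger principle, the hypothesis holds for all $\lambda$ strictly below the value at which a second one appears. We let $\phi$ be the positive, $L^2$-normalized eigenfunction, $P$ the orthogonal projection onto $\phi^\perp$, and $g=\int\phi^4\,dy$.

A guided wave $a(t,x)\phi(y)$ disperses in one direction only, so the cubic term acts on it as a long range potential. For the cubic NLS on the line, this produces a logarithmic phase correction. The small data theory is well understood \cite{Oz,HN,IT1}. Large data were treated by Deift and Zhou using inverse scattering \cite{DZ2}, and their analysis extends to small perturbations of the equation \cite{DZ1}. Some localization of the data is necessary \cite{Ch}. Without integrability, one can construct solutions with large prescribed final states \cite{KM,ShW} or with strongly oscillating data \cite{CN}. Georgiev and Ozawa \cite{GO} proved completeness for solutions that are assumed to decay pointwise at the linear rate.

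On waveguides with one free direction, the results on modified scattering concern small data. Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV} treated $\R\times\mathbb T^d$, Liu \cite{Liu} lowered the regularity needed there, and Hani and Thomann \cite{HT} treated harmonic trapping. Large data scattering is known when the nonlinearity is short range in the free directions, see for instance \cite{ACS,CG,TV}. Those proofs use Morawetz estimates, which give no rate of decay. The usual source of a rate is the pseudoconformal law \cite{GV}, and this law is lost because of the anisotropy, as pointed out in \cite{ACS}.

To our knowledge, the following is the first modified scattering theorem on a waveguide, open or closed, that holds for data of every size.

\begin{theorem}\label{thm:main}
Assume Hypothesis \ref{hyp}, and let $u$ be the solution of \eqref{eq:main} with $\langle z\rangle u_0\in H^1(\R^3)$. Then:

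(a) For $t\ge1$,
\begin{equation}\label{eq:decay}
\|u(t)\|_{L^4}\lesssim t^{-\frac14},\qquad \|Pu(t)\|_{L^4}\lesssim t^{-\frac34}.
\end{equation}

(b) There exist $a_+\in H^1(\R)$ and $u_+\in H^1(\R^3)$ such that, as $t\to+\infty$,
\begin{equation}\label{eq:asymp}
\Big\|u(t)-e^{i\omega t}\phi(y)\,\mathcal F_x^{-1}\Big[e^{-it\xi^2-\frac{ig}2|\hat a_+(\xi)|^2\log t}\,\hat a_+(\xi)\Big]-e^{it\Delta}u_+\Big\|_{H^1(\R^3)}\longrightarrow0 .
\end{equation}
\end{theorem}

Negative times follow by time reversal. The guided channel is really present, and it can carry any amount of mass.

\begin{corollary}\label{cor}
We have $M(u_0)=\|a_+\|_{L^2}^2+\|u_+\|_{L^2}^2$ and
\[
E(u_0)=\|\partial_xa_+\|_{L^2}^2-\omega\|a_+\|_{L^2}^2+\|\nabla u_+\|_{L^2}^2 .
\]
In particular $a_+\ne0$ if $E(u_0)<0$, and there are such data of every positive mass. If $a_+\ne0$, then $\|u(t)\|_{L^4}\sim t^{-1/4}$ for large $t$, and $u$ is not asymptotic in $L^2$ to any solution of the linear equation.
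\end{corollary}

Section \ref{sec:bounds} contains the Morawetz estimates and a proof that $Pu$ scatters. In Section \ref{sec:energy} we recover the pseudoconformal decay, up to an arbitrarily small power of $t$, and derive the equation of the guided wave. Section \ref{sec:line} is devoted to that equation. Theorem \ref{thm:main} is proved in Section \ref{sec:complete}, and the linear estimates are collected in Section \ref{sec:add}.

\begin{remark}
We neither assume nor prove the pointwise bound $|u|\lesssim t^{-1/2}$. Guides with several modes are not covered. In such a guide the excited modes keep their transverse energy, and the argument of Section \ref{sec:energy} does not apply.
\end{remark}

We now describe the proof. Let $K$ be the pseudoconformal energy in the $x$ direction and $B$ the transverse energy, both defined in \eqref{eq:KB}. They satisfy
\[
\frac d{dt}(K+B)\le-\frac Kt .
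\]
If $B$ were constant, we would obtain $K\lesssim t^{-1}$. However $B$ is large, and the nonlinearity exchanges energy between $B$ and $K$. We therefore need the oscillation of $B$ on $[T,2T]$ to be small compared with $K$, before any rate of decay is known. The interaction Morawetz estimate in the $x$ direction \cite{PV,CGT} bounds the cubic source of radiation by $K^{1/4}$ in $L^2_{t,x}$, which leads to an oscillation of size $K^{1/2}$. Most of this source is nonresonant, because the guided mode lies below the continuous spectrum. After a normal form correction \cite{Sh} the source has size $K^{7/12}$, and its contribution to the oscillation is $K^{13/12}$. To estimate the corrected source we use the Morawetz identity for $u$ and its translates, as in \cite{IT2}. The splitting into a bound state and radiation, controlled by local decay and Strichartz estimates, is taken from the theory of small solitons \cite{SW,Mi}.

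The guided wave then solves a perturbed cubic NLS on the line. For large data the pseudoconformal law lets the derivative of its profile grow like $t^{1/2}$, which is just too fast for the phase to be determined. We gain a power of $t$ from two virial identities, the second of which uses McCann's displacement convexity \cite{Mc}, and from Widman's hole-filling argument \cite{Wi}. After that we apply the wave packet method of Ifrim and Tataru \cite{IT1}, written as a smoothing of the profile at frequency $\sqrt t$ as in \cite{Liu}.

\subsection{Standard notations}

Implicit constants may depend on $V$ and $u_0$. We write $A\lesssim t^{c+}$ if $A\lesssim_\varepsilon t^{c+\varepsilon}$ for every $\varepsilon>0$. The Fourier transform $\hat f=\mathcal F_xf$ is unitary, and $\|\cdot\|_p$ is the $L^p$ norm in all the spatial variables of a function. The letters $T,T'$ denote dyadic numbers $\ge1$, and $I_T=[T,2T]$. We put $h^l(x)=h(x+l)$.

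From now on we replace $u$ by $e^{-i\omega t}u$. The equation becomes $\cL u=|u|^2u$, where
\[
L=H+\omega\ge0,\qquad \cL=i\partial_t+\partial_x^2-L,\qquad U(t)=e^{it(\partial_x^2-L)} .
\]
Let $D=\partial_x-\frac{ix}{2t}=e^{ix^2/4t}\partial_xe^{-ix^2/4t}$. The operator $tD$ commutes with $\cL$ and $P$, and $D$ obeys the Leibniz rule on products of the form $h_1\bar h_2h_3$.

\subsubsection{Norms}
We write $h^*=|h|+|\nabla_yh|$ and $\|h\|_{L^2_\pm}=\|\langle y\rangle^{\pm2}h\|_{L^2(\R^3)}$. On a time interval $I$, solutions and sources are measured in
\[
S(I)=L^\infty_tL^2\cap L^{8/3}_tL^4\cap L^2_tL^2_-,\qquad N(I)=L^1_tL^2+L^{8/5}_tL^{4/3}+L^2_tL^2_+ .
\]
Decay is measured by
\[
X_T(h)=\|h\|_{L^{8/3}(I_T;L^4)},\qquad Z_T(h)=\|h\|_{L^2(I_T;L^2_-)}+\|h\|_{L^\infty(I_T;L^2_-)} .
\]
The weight $\Phi=\langle y\rangle^{-4}$ is used to dominate Schwartz functions of $y$.

\subsubsection{Forms}
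We decompose $u=a(t,x)\phi(y)+\eta$ with $\eta=Pu$, and we set
\begin{equation}\label{eq:KB}
K=\|Du\|_2^2+\tfrac12\|u\|_4^4,\qquad B=\langle Lu,u\rangle=\langle L\eta,\eta\rangle .
\end{equation}
The terms of the nonlinearity that contain $\eta$ are
\begin{equation}\label{eq:N}
\cN=|u|^2u-|a|^2a\phi^3,\qquad\text{and}\qquad \cN^*\lesssim|a|^2\Phi^2\eta^*+|\eta|^2\eta^* .
\end{equation}
Finally, $b_l=\partial_x(a\,\overline{a^l})$.

\section{Large Data Bounds}\label{sec:bounds}

\subsection{Well-posedness and the pseudoconformal identity}

By the standard theory \cite{Ca}, $u$ is global and bounded in $H^1$, and $u,\nabla u,xu\in C_tL^2\cap L^{8/3}_{t,loc}L^4$. The computations of Sections \ref{sec:bounds} and \ref{sec:energy} are justified by approximating $u_0$ with Schwartz data.

Let $\rho,p,e,\pi$ be the integrals in $y$ of $|u|^2$, $\im(\bar uu_x)$, $|u_x|^2$, $|u|^4$. Since $V$ does not depend on $x$,
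\begin{equation}\label{eq:cons}
\rho_t+2p_x=0,\qquad p_t+\partial_x\left(2e-\tfrac12\rho_{xx}+\tfrac12\pi\right)=0 .
\end{equation}
We have $\|Du\|_2^2=\int(e-\frac xtp+\frac{x^2}{4t^2}\rho)\,dx$. Hence \eqref{eq:cons} and the conservation of $E+\omega M$ give
\begin{equation}\label{eq:pc}
\frac d{dt}(K+B)=-\frac1t\Big(2\|Du\|_2^2+\tfrac12\|u\|_4^4\Big)\le-\frac Kt .
\end{equation}
Thus $K$ is bounded on $[1,\infty)$ and $\int_1^\infty K\,dt/t<\infty$. Since $|\partial_x|a||\le|Da|$, we also have
\begin{equation}\label{eq:aK}
\|a\|_4+\|\eta\|_4\lesssim K^{\frac14},\qquad \|a\|_\infty^3\lesssim\|a\|_4^2\|Da\|_2\lesssim K .
\end{equation}

\subsection{The Morawetz estimate}

Define
\[
\cM(I)=\|u\|^6_{L^6(I;L^6_xL^3_y)}+\|u\|^6_{L^6(I;L^\infty_xL^2_y)}+\sup_{|l|\le1}\|b_l\|^2_{L^2(I\times\R)} .
\]
This quantity controls $\int_I(\|a\|_6^6+\|a\|_\infty^6)\,dt$.

\begin{lemma}\label{lem:mor}
We have $\cM([0,\infty))\lesssim1$ and $\cM(I_T)\lesssim T^{-1}+\sup_{I_T}K^{1/2}$.
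\end{lemma}

\begin{proof}
For $|l|\le1$ let $\mathcal I=\iint_{x'<x}\big(p(x)\rho^l(x')-\rho(x)p^l(x')\big)\,dx\,dx'$. By \eqref{eq:cons},
\[
\mathcal I'=\int2\Lambda_l+\tfrac12(\pi\rho^l+\rho\pi^l)\,dx,
\]
where
\[
\Lambda_l=e\rho^l+\rho e^l-2pp^l+\tfrac12\rho_x\rho^l_x=\iint\big|\partial_x\big(u(x,y)\bar u(x+l,y')\big)\big|^2dy\,dy' .
\]
Projecting onto $\phi(y)\phi(y')$ gives $|b_l|^2\le\Lambda_l$. Since $p^2+\frac14\rho_x^2\le\rho e$, we also have $\rho_x^2\le\Lambda_0$. Moreover $\|\rho\|_\infty^3\lesssim\|\rho\|_1\|\rho_x\|_2^2$ and $\|u\|_{L^3_y}^6\le\rho\pi$. It therefore suffices to bound the increments of $\mathcal I$. The first claim follows from $|\mathcal I|\lesssim1$.

For the second claim let $\mathcal V=\iint(x-x')_+\rho(x)\rho^l(x')\,dx\,dx'$, so that $\mathcal V'=2\mathcal I$. Since $p=\frac x{2t}\rho+\int\im(\bar uDu)\,dy$, the difference $\mathcal R=\mathcal I-\mathcal V/(2t)$ is $O(K^{1/2}+t^{-1})$. It remains to integrate the identity $\mathcal I'=\mathcal R'+\mathcal R/t$ over $I_T$.
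\end{proof}

\subsection{Scattering of the radiation}

\begin{prop}\label{prop:rad}
We have $\eta^*\in S([0,\infty))$. As $t\to\infty$, $U(-t)\eta(t)$ converges in $L^2_xH^1_y$ to some $\eta_+=P\eta_+$, and $K(t)\to0$.
\end{prop}

\begin{proof}
The Gagliardo--Nirenberg inequality in $y$ gives $\|u\|_4^4\lesssim\|u\|^2_{L^\infty_xL^2_y}$, so $\|u(t)\|_4\in L^{12}_t$ by Lemma \ref{lem:mor}. This function is uniformly continuous, because $u$ is bounded in $H^1$ and $u_t$ is bounded in $H^{-1}$. Hence $\|u(t)\|_4\to0$, and so $\|\eta(t)\|_4+\|a(t)\|_\infty\to0$.

By H\"older's inequality,
\begin{equation}\label{eq:holder}
\||\eta|^2\eta^*\|_{L^{8/5}L^{4/3}}\le\|\eta\|_{L^\infty L^4}^{4/3}\|\eta^*\|_{L^{8/3}L^4}^{5/3}.
\end{equation}
We apply Lemma \ref{lem:str} to
\begin{equation}\label{eq:eta}
\cL\eta=P\big(|a|^2a\phi^3+\cN\big).
\end{equation}
In view of \eqref{eq:N}, the norm $\mathcal Y=\|\eta^*\|_{S([t_0,t_1])}$ satisfies
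\[
\mathcal Y\lesssim1+\|a\|_{L^6_{t,x}}^3+\|a\|_{L^\infty_{t,x}}^2\mathcal Y+\|\eta\|_{L^\infty L^4}^{4/3}\mathcal Y^{5/3}.
\]
For large $t_0$, a continuity argument bounds $\mathcal Y$ uniformly in $t_1$. It follows that $\|(|u|^2u)^*\|_{N([t,\infty))}\to0$. By Lemma \ref{lem:str} again, $U(-t)\eta(t)$ converges in $L^2_xH^1_y$. Then $B$ converges, and so does $K$, since $K+B$ is monotone. The limit of $K$ is zero because $K/t$ is integrable.
\end{proof}

\section{The Energy Estimate}\label{sec:energy}

The purpose of this section is to turn the convergence $K\to0$ into an almost optimal rate.

\begin{prop}\label{prop:energy}
We have $K(t)\lesssim t^{-1+}$ and $X_T(\eta^*)+\|\eta\|_{L^2(I_T;L^2_-)}\lesssim T^{-\frac14+}$.
\end{prop}

Fix $\alpha\in(0,1)$ and define the envelope
\[
k_T=T^{-\alpha}\sup_{1\le t\le2T}\big(1+t^\alpha K(t)\big).
\]
Then $T^\alpha k_T$ is nondecreasing and at least $1$, and $K\le k_T$ on $I_T$. By Proposition \ref{prop:rad}, $k_T\to0$. By \eqref{eq:aK} and Lemma \ref{lem:mor}, on $I_T$ we have
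\begin{equation}\label{eq:k}
\|a\|_4+\|\eta\|_4\lesssim k_T^{1/4},\qquad\|a\|_\infty\lesssim k_T^{1/3},\qquad\cM(I_T)\lesssim k_T^{1/2}.
\end{equation}

\subsection{The normal form correction}

Since $L\ge\omega$ on the range of $P$, we can define $\psi=L^{-1}P\phi^3$. This is a Schwartz function, because $(-\Delta_y+\omega)\psi=P\phi^3-V\psi$. The natural correction to $\eta$ is $|a|^2a\psi$, but it loses derivatives. We regularize it in a Galilean invariant way. Fix $\varphi\in C_c^\infty(-1,1)$ with $\int\varphi=1$, and set
\[
Q=a^h\,\overline{a^{h+l}}\,a^l,\qquad f=\iint\varphi(h)\varphi(l)\,Q\,dh\,dl,\qquad\zeta=\eta+f\psi .
\]
Then $\zeta=P\zeta$, and \eqref{eq:eta} becomes
\begin{equation}\label{eq:zeta}
\cL\zeta=P\cG,\qquad\cG=(|a|^2a-f)\phi^3+\psi\,(i\partial_t+\partial_x^2)f+\cN .
\end{equation}
Put $\sigma=\big||a|^2a-f\big|+|(i\partial_t+\partial_x^2)f|$ and $m=(i\partial_t+\partial_x^2)a=\int|u|^2u\phi\,dy$.

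\begin{lemma}\label{lem:nf}
On every interval $I$,
\begin{equation}\label{eq:sigma2}
\|\sigma\|_{L^2(I\times\R)}\lesssim\|a\|_{L^\infty(I\times\R)}\,\cM(I)^{1/2},
\end{equation}
and at every time
\begin{equation}\label{eq:sigma43}
\|\sigma\|_{4/3}\lesssim\|a\|_4\sup_{|l|\le1}\|b_l\|_2+\|a\|_\infty^2\|u\|_4^3 .
\end{equation}
Moreover,
\begin{equation}\label{eq:f}
\|f\|_{L^\infty(I_T;L^2)}\lesssim k_T^{5/6},\qquad\|f\|_{L^2(I_T;L^2)}\lesssim k_T^{1/4},\qquad\|f\|_{L^{8/3}(I_T;L^4)}\lesssim k_T^{3/8}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\partial_1,\partial_2,\partial_3$ differentiate the three factors of $Q$. Then
\[
(\partial_1+\partial_2+\partial_3)^2-\partial_1^2+\partial_2^2-\partial_3^2=2(\partial_1+\partial_2)(\partial_2+\partial_3)=2\partial_h\partial_l .
\]
Hence $(i\partial_t+\partial_x^2)Q=2\partial_h\partial_lQ+Q_m$, where $Q_m$ is a signed sum of three terms, in each of which one factor $a$ is replaced by $m$. Integrating by parts in $l$,
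\[
(i\partial_t+\partial_x^2)f=\iint\big(-2\varphi(h)\varphi'(l)\,\partial_hQ+\varphi(h)\varphi(l)\,Q_m\big)\,dh\,dl .
\]
Since $Q=|a|^2a$ at $h=l=0$, the difference $f-|a|^2a$ is likewise an integral of $\partial_hQ$ and $\partial_lQ$ against finite measures on $[-1,1]^2$. Now
\[
\partial_hQ=(b_l)^h\,a^l,\qquad\partial_lQ=(b_h)^l\,a^h,\qquad|m|\lesssim\min\big(\|u\|_{L^3_y}^3,\|u\|_{L^4_y}^3\big).
\]
As $a$ is bounded, \eqref{eq:sigma2} and \eqref{eq:sigma43} follow from the inequalities of Minkowski and H\"older.

Finally $\|f\|_p\lesssim\|a\|_{3p}^3$. We obtain \eqref{eq:f} from \eqref{eq:k} and the bounds
\[
\|a\|_6^3\le\|a\|_\infty\|a\|_4^2,\qquad\int_{I_T}\|a\|_{12}^8\,dt\le\sup_{I_T}\|a\|_{12}^2\int_{I_T}\|a\|_6^3\|a\|_\infty^3\,dt\lesssim k_T .\qedhere
\]
\end{proof}

\subsection{Decay of the corrected radiation}

By \eqref{eq:N} and \eqref{eq:zeta}, we have $\cG^*\lesssim F+G$ with
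\[
F=\sigma\Phi+|a|^2\Phi^2\eta^*,\qquad G=|\eta|^2\eta^* .
\]
Let $Y_T=Z_T(\zeta^*)+X_T(\zeta^*)^2$. From \eqref{eq:f},
\begin{equation}\label{eq:etaY}
X_T(\eta^*)^2\lesssim Y_T+k_T^{3/4},\qquad\|\eta^*\|_{L^2(I_T;L^2_-)}\lesssim Y_T+k_T^{1/4}.
\end{equation}
Hence \eqref{eq:k}, \eqref{eq:sigma2} and \eqref{eq:holder} give
\begin{equation}\label{eq:FG}
\|F\|_{L^2(I_T;L^2_+)}\lesssim k_T^{7/12}+k_T^{2/3}Y_T,\qquad\|G\|_{L^{8/5}(I_T;L^{4/3})}\lesssim k_T^{1/3}\big(Y_T+k_T^{3/4}\big)^{5/6}.
\end{equation}

\begin{lemma}\label{lem:Y}
As $T\to\infty$, $Y_T=o(k_T^{1/2})$.
\end{lemma}

\begin{proof}
We first check the hypotheses of Lemma \ref{lem:delay} for \eqref{eq:zeta}. We have $\langle y\rangle\zeta^*(0)\in L^2$. By \eqref{eq:sigma2}, Lemma \ref{lem:mor} and Proposition \ref{prop:rad}, $F\in L^2L^2_+$ and $G\in L^{8/5}L^{4/3}$ on $[0,\infty)$. By interpolation $\eta^*\in L^4L^3$, so $G\in L^{4/3}L^1$ as well.

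By Young's inequality, both right hand sides in \eqref{eq:FG} are $O\big(k_T^{1/12}(k_T^{1/2}+Y_T)\big)$. Choose $\beta\in(\frac\alpha2,\frac12)$, and let $c=\beta-\frac\alpha2$ and $y_T=Y_T/k_T^{1/2}$. Since $k_{T'}\le(T/T')^\alpha k_T$ for $T'\le T$, Lemma \ref{lem:delay} gives
\[
y_T\lesssim T^{-c}+\sum_{T'\le T}(T'/T)^c\,k_{T'}^{1/12}(1+y_{T'})\le o(1)\Big(1+\max_{T'\le T}y_{T'}\Big).
\]
Each $y_T$ is finite. Therefore $y_T$ is bounded, and then it tends to zero.
\end{proof}

\begin{lemma}\label{lem:B}
As $T\to\infty$, $\sup_{t\in I_T}|B(t)-B(T)|=o(k_T)$.
\end{lemma}

\begin{proof}
On $I_T$, by \eqref{eq:f} and Lemma \ref{lem:Y},
\[
|B-\langle L\zeta,\zeta\rangle|\lesssim\|f\|_2^2+\|f\|_2\|\zeta\|_{L^2_-}\lesssim k_T^{4/3}.
\]
By \eqref{eq:zeta}, $\frac d{dt}\langle L\zeta,\zeta\rangle=2\im\langle\cG,L\zeta\rangle$, which is $O(\int\cG^*\zeta^*dz)$. By \eqref{eq:FG} and Lemma \ref{lem:Y},
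\[
\int_{I_T}\!\int(F+G)\zeta^*\,dz\,dt\lesssim k_T^{7/12}\,Y_T+k_T^{1/3}\big(Y_T+k_T^{3/4}\big)^{4/3}=o(k_T).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:energy}}

By \eqref{eq:pc}, $\frac d{dt}\big[t(K+B-B(T))\big]\le B-B(T)$. Hence Lemma \ref{lem:B} gives
\begin{equation}\label{eq:step}
K(t)\le\frac Tt\,K(T)+o(k_T),\qquad t\in I_T .
\end{equation}
In particular
\[
(2T)^\alpha K(2T)\le2^{\alpha-1}\,T^\alpha K(T)+o(T^\alpha k_T).
\]
Since $2^{\alpha-1}<1$ and $T^\alpha k_T$ is nondecreasing, iteration gives $T^\alpha K(T)\le C+o(T^\alpha k_T)$. By \eqref{eq:step} the same bound holds for $t^\alpha K(t)$ on $I_T$, and therefore on $[1,2T]$. This means that $T^\alpha k_T\le C+o(T^\alpha k_T)$, so $k_T\lesssim T^{-\alpha}$. As $\alpha<1$ is arbitrary, the proposition follows from \eqref{eq:etaY} and Lemma \ref{lem:Y}.\qed

\subsection{The asymptotic equation}

The guided wave satisfies
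\begin{equation}\label{eq:a}
(i\partial_t+\partial_x^2)a=g|a|^2a+n,\qquad n=\int\cN\phi\,dy .
\end{equation}

\begin{lemma}\label{lem:n}
Let $\kappa=\frac1{50}$. Then $\|n\|_{L^1(I_T;L^2)}\lesssim T^{-\frac13}$ and $\|Dn\|_{L^1(I_T;L^2)}\lesssim T^{-\frac12-\kappa}$.
\end{lemma}

\begin{proof}
All time norms are taken over $I_T$. Proposition \ref{prop:energy} and \eqref{eq:aK} give
\[
\|Du\|_{L^\infty L^2}\lesssim T^{-\frac12+},\quad\|u\|^2_{L^8L^4}\lesssim T^{-\frac14+},\quad\|a\|_{L^4L^\infty}^2\lesssim T^{-\frac16+},\quad\|a\|_{L^2L^\infty}\lesssim T^{\frac16+}.
\]
Let $W=\|D\eta\|_{S(I_T)}$, which is finite. Rescaling $x$ in the embedding $W^{1,4}(\R^3)\subset L^\infty$ yields $\|h\|_\infty\lesssim\|h^*\|_4^{3/4}\|\partial_xh\|_4^{1/4}$. With $h=e^{-ix^2/4t}\eta$ we obtain
\begin{equation}\label{eq:etainf}
\|\eta\|_{L^2L^\infty}\lesssim T^{\frac18}X_T(\eta^*)^{\frac34}W^{\frac14}\lesssim T^{-\frac1{16}+}W^{\frac14}.
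\end{equation}
We apply Lemma \ref{lem:str} to $tD\eta$. We have
\[
|D(|u|^2u)|\lesssim|u|^2|D\eta|+|a|^2|Da|\phi^3+|\eta|^2|Da|\phi,
\]
and we place these terms in $L^{8/5}L^{4/3}$, $L^2L^2_+$ and $L^1L^2$ respectively. The result is
\[
W\lesssim T^{-\frac12+}+T^{-\frac14+}W+T^{-\frac23+}+T^{-\frac58+}W^{\frac12}.
\]
Thus $W\lesssim T^{-\frac12+}$, and \eqref{eq:etainf} gives $\|\eta\|_{L^2L^\infty}\lesssim T^{-\frac3{16}+}$. Every monomial in $\cN$ contains $\eta$. Consequently
\begin{align*}
\|n\|_{L^1L^2}&\lesssim\|a\|^2_{L^4L^\infty}\|\eta\|_{L^2L^2_-}+\|\eta\|^2_{L^2L^\infty}\lesssim T^{-\frac5{12}+}+T^{-\frac38+},\\
\|Dn\|_{L^1L^2}&\lesssim\|a\|^2_{L^4L^\infty}W+\big(\|a\|_{L^2L^\infty}+\|\eta\|_{L^2L^\infty}\big)\|\eta\|_{L^2L^\infty}\|Du\|_{L^\infty L^2}\lesssim T^{-\frac12-\frac1{48}+}.\qedhere
\end{align*}
\end{proof}

\section{The Cubic NLS on the Line}\label{sec:line}

We study \eqref{eq:a} in the variables $\tau=1/t$ and $v=x/t$. Define the profile $q$ by
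\begin{equation}\label{eq:profile}
\sqrt g\,a(t,x)=t^{-\frac12}e^{ix^2/4t}\,\overline{q(\tau,v)} .
\end{equation}
Then $\|q\|_2=\sqrt g\|a\|_2$, $\|q_v\|_2=\sqrt g\,t\|Da\|_2$ and $\|q\|_4^4=g^2t\|a\|_4^4$. The equation becomes
\begin{equation}\label{eq:q}
iq_\tau+q_{vv}=\tau^{-1}|q|^2q+r,\qquad0<\tau\le1,
\end{equation}
where $\|r\|_2=\sqrt g\,t^2\|n\|_2$ and $\|r_v\|_2=\sqrt g\,t^3\|Dn\|_2$. Since $\|xa\|_2\lesssim t$, Lemma \ref{lem:n} shows that
\begin{equation}\label{eq:r}
\|\langle v\rangle q(\tau)\|_2\lesssim1,\qquad\int_0^\tau\|r(s)\|_2\,ds\lesssim\tau^{\frac13},\qquad\int_0^\tau s^{\frac12}\|r_v(s)\|_2\,ds\lesssim\tau^\kappa .
\end{equation}
Nothing else about $u$ is used in this section, and its notation is independent of the previous ones.

\begin{prop}\label{prop:line}
Let $q\in C((0,1];H^1(\R))$ satisfy \eqref{eq:q} and \eqref{eq:r}, and let $A=\|q_v\|_2^2$. Then:

(a) $\tau A(\tau)+\|q(\tau)\|_4^4\lesssim1$ and $\int_0^1A\,d\tau<\infty$.

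(b) There is $\delta>0$ such that $\tau A(\tau)\lesssim\tau^\delta$.

(c) There is $q_0\in L^2$ such that $\|q(\tau)-e^{-i|q_0|^2\log\tau}q_0\|_2\to0$ as $\tau\to0$.
\end{prop}

\begin{proof}[Proof of (a)]
Let $\cE=\tau A+\frac12\|q\|_4^4$. Since $\|q\|_\infty^3\lesssim\|q\|_4^2A^{1/2}$, we have $\|q\|_6^3\lesssim\tau^{-1/6}\cE^{5/6}$. From \eqref{eq:q},
\[
|\cE'-A|\lesssim\tau A^{\frac12}\|r_v\|_2+\|q\|_6^3\|r\|_2\lesssim(1+\cE)\big(\tau^{\frac12}\|r_v\|_2+\tau^{-\frac16}\|r\|_2\big).
\]
The last factor has integral $O(\tau^\kappa)$ over $(0,\tau)$. We conclude by Gronwall's inequality, integrating backward from $\tau=1$.
\end{proof}

With $\Gamma(\tau)=\int_0^\tau A$, the same computation gives
\begin{equation}\label{eq:EG}
\cE(\tau)-\cE(\tau_1)=\Gamma(\tau)-\Gamma(\tau_1)+O(\tau^\kappa),\qquad0<\tau_1\le\tau .
\end{equation}
To prove (b) we will show that, up to a small error, a fixed fraction of $\Gamma(2\theta)$ comes from the interval $[\theta,2\theta]$.

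Let $\rho=|q|^2$, $j=2\im(\bar qq_v)$ and $e=|q_v|^2$, so that $4\rho e=j^2+\rho_v^2$. In the sense of distributions,
\begin{equation}\label{eq:hydro}
\rho_\tau+j_v=s_0,\qquad j_\tau+\partial_v\big(4e+\tau^{-1}\rho^2-\rho_{vv}\big)=s_1,
\end{equation}
with $s_0=2\im(\bar qr)$ and $s_1=2\re(\bar rq_v-\bar qr_v)$. The virial identities below are justified by mollifying in $v$.

Fix $\theta\le\frac12$ and put
\[
\ell=\theta^{\frac12},\qquad d=\Gamma(2\theta)-\Gamma(\theta)+\theta^\kappa,\qquad\chi(\tau)=\chi_0(\tau/\theta),
\]
where $0\le\chi_0\in C_c^\infty(1,2)$ and $\int\chi_0(s)\,ds/s=1$. A tilde denotes convolution in $v$ with $(2\ell)^{-1}\exp(-|v|/\ell)$. Thus
\[
\tilde h-\ell^2\tilde h_{vv}=h,\qquad\ell|\tilde h_v|\le\widetilde{|h|}.
\]
Let $\epsilon=\frac18$ and $\mu=\tilde\rho+\epsilon$. By the Cauchy--Schwarz inequality and (a),
\begin{gather}
\widetilde{|j|},\ \widetilde{|\rho_v|}\le2(\mu\tilde e)^{\frac12},\qquad\widetilde{|s_0|}\le2\big(\mu\,\widetilde{|r|^2}\big)^{\frac12},\label{eq:CS}\\
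\|\mu\|_\infty\lesssim\theta^{-\frac14},\qquad\|\tilde s_0/\mu\|_\infty\lesssim\theta^{-\frac14}\|r\|_2,\qquad\|\tilde s_0\|_1\lesssim\|r\|_2 .\label{eq:sup}
\end{gather}
The constants below do not depend on $\theta$.

\subsection{The high frequency estimate}

The potential energy at scales below $\ell$ is measured by $\cH=\|\rho\|_2^2-\|\tilde\rho\|_2^2$. Note that $0\le\cH\le2\int\rho(\rho-\tilde\rho)$.

\begin{lemma}\label{lem:high}
We have $\displaystyle\int\chi\Big(\frac{\cH}\tau+\int\frac{\rho_v^2}\mu\,dv\Big)d\tau\lesssim d$.
\end{lemma}

\begin{proof}
Let $\tau\in[\theta,2\theta]$, and set
\[
b=\frac{\ell\mu_v}\mu,\qquad\lambda=\frac{\rho+\epsilon}\mu,\qquad w=-\ell b .
\]
Then $|b|\le1$, and direct differentiation gives
\[
w_v=\lambda-1+b^2,\qquad w_{vv}=\frac{\rho_v}\mu+O\big(\ell^{-1}(1+\lambda)|b|\big).
\]
Since $\mu|\lambda-1|=\ell^2|\tilde\rho_{vv}|\le\ell\,\widetilde{|\rho_v|}$, \eqref{eq:CS} shows that both $\mu b^2$ and $\mu(\lambda-1)^2$ are at most $4\theta\tilde e$. Using $|b|\le1$ and $\rho\le\lambda\mu$, we deduce
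\begin{equation}\label{eq:b}
\int\mu(1+\lambda)^2b^2\lesssim\theta A,\qquad\int\big(|j|+|\rho_v|\big)|w|\lesssim\theta A .
\end{equation}
Moreover $\tilde\lambda\le1+\tilde w_v\le2$, so that
\begin{equation}\label{eq:lam}
\int\lambda\tilde h\le2\int h\qquad\text{for }h\ge0 .
\end{equation}
By \eqref{eq:hydro},
\[
\frac d{d\tau}\int jw=\int4ew_v+\int jw_\tau+\frac1\tau\int\rho^2w_v+\int\rho_vw_{vv}+\int s_1w .
\]
We estimate these five terms in order. The first is at least $\int4\rho e/\mu-4A$.

For the second, the relations $\mu_\tau=-\tilde j_v+\tilde s_0$ and $\ell^2\tilde j_{vv}=\tilde j-j$ give
\[
w_\tau=-\frac j\mu+O\bigg(\frac{\widetilde{|j|}+\ell\,\widetilde{|s_0|}}\mu\bigg).
\]
We use $|j|\le2(\lambda\mu e)^{1/2}$, \eqref{eq:CS}, \eqref{eq:lam} and $\ell A^{1/2}\lesssim1$ to obtain
\[
\int jw_\tau\ge-\int\frac{j^2}\mu-CA-C\|r\|_2 .
\]

For the third, we write $\rho^2=\rho\lambda\mu-\epsilon\rho$ and use $\lambda w_v\ge\lambda(\lambda-1)\ge\lambda-1$. Together with \eqref{eq:b}, this gives
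\[
\int\rho^2w_v\ge\int\rho(\rho-\tilde\rho)+\epsilon\int\rho_vw\ge\tfrac12\cH-C\theta A .
\]

By \eqref{eq:b}, the fourth term is at least $\int\rho_v^2/\mu-C(A\int\rho_v^2/\mu)^{1/2}\ge-CA$. The fifth is $O(\|r\|_2+\ell\|r_v\|_2)$, since $|w|\le\ell$. Altogether,
\[
\frac{\cH}{2\tau}+\int\frac{\rho_v^2}\mu\le\frac d{d\tau}\int jw+C\big(A+\|r\|_2+\ell\|r_v\|_2\big).
\]
We multiply by $\chi$ and integrate by parts in $\tau$. The lemma follows from \eqref{eq:b} and \eqref{eq:r}.
\end{proof}

\subsection{The low frequency estimate}

\begin{lemma}\label{lem:low}
For every $\tau_1\in(0,\theta]$,
\[
\Xi:=2\big(\Gamma(\theta)-\Gamma(\tau_1)\big)+2\tau_1A(\tau_1)\le\tfrac32\Gamma(2\theta)+Cd,
\]
where $C$ does not depend on $\tau_1$.
\end{lemma}

\begin{proof}
We abbreviate $\Gamma=\Gamma(2\theta)$. The velocity $c=\tilde j/\mu$ belongs to $C([\tau_1,2\theta];H^2)$, and
\begin{equation}\label{eq:mu}
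\mu_\tau+(c\mu)_v=\tilde s_0,\qquad\mu c^2\le4\tilde e .
\end{equation}
Let $\Theta(\tau,v)$ be the position at time $\tau_1$ of the trajectory of $c$ through $(\tau,v)$. The multiplier is now the displacement $w=v-\Theta$. It satisfies
\[
w_\tau+cw_v=c,\qquad w(\tau_1)=0,\qquad w_v<1 .
\]
We have $\|c\|_\infty\lesssim(A/\ell)^{1/2}$ and $\frac d{d\tau}\int\mu w^2=\int(2\mu cw+\tilde s_0w^2)$. By \eqref{eq:mu}, \eqref{eq:sup}, \eqref{eq:r} and Gronwall's inequality, for $\tau\le2\theta$,
\begin{equation}\label{eq:w}
\|w\|_\infty\lesssim\theta^{\frac14},\qquad\int\mu w^2\lesssim\theta\,\Gamma .
\end{equation}

We first estimate $\int\tilde\rho^2w_v$ at a fixed time $\tau\in[\theta,2\theta]$. Let $\Psi(s)=0$ for $s\le\epsilon$, and for $s\ge\epsilon$ let
\[
\Psi(s)=(s-\epsilon)^2-2\epsilon\Sigma(s),\qquad\Sigma(s)=s\log(s/\epsilon)-s+\epsilon .
\]
Then $\Psi$ is convex, $0\le\Psi'(s)\le2s$ for $s\ge0$, and $\mu\Psi'(\mu)-\Psi(\mu)=\tilde\rho^2$. Let $\mu^\flat$ solve the continuity equation in \eqref{eq:mu} without source, with $\mu^\flat=\mu$ at time $\tau$. Thus $\mu^\flat(\tau_1,\Theta)\Theta_v=\mu$. The function $s\mapsto s\Psi(\mu/s)$ is convex, and its derivative at $s=1$ is $-\tilde\rho^2$. Therefore
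\[
\int\Psi(\mu^\flat(\tau_1))=\int\Theta_v\,\Psi(\mu/\Theta_v)\ge\int\Psi(\mu(\tau))+\int\tilde\rho^2w_v .
\]
Integrating along the flow and using \eqref{eq:sup} and \eqref{eq:r}, we find at time $\tau_1$ that $\|\mu^\flat-\mu\|_1\lesssim\theta^{1/3}$ and $|\log(\mu^\flat/\mu)|\lesssim\theta^{1/12}$. Since $\mu\lesssim\theta^{-1/4}$, we may replace $\mu^\flat(\tau_1)$ by $\mu(\tau_1)$ above at the cost of $O(\theta^{1/12})$. Next, by \eqref{eq:CS} and \eqref{eq:sup},
\[
\Big|\frac d{d\tau}\int\Sigma(\mu)\Big|=\Big|\int\frac{\tilde j\mu_v}\mu+\int\tilde s_0\log\frac\mu\epsilon\Big|\le4A+C\theta^{-\frac14}\|r\|_2 .
\]
As $8\epsilon=1$, it follows that
\[
\int\tilde\rho^2w_v\le\|\tilde\rho(\tau_1)\|_2^2-\|\tilde\rho(\tau)\|_2^2+\Gamma+C\theta^{\frac1{12}} .
\]
At each time $\|\tilde\rho\|_2^2=2\cE-2\tau A-\cH$. Hence \eqref{eq:EG} gives
\begin{equation}\label{eq:press}
\int\tilde\rho^2w_v\le-\Xi+2\tau A+\cH+\Gamma+C\theta^\kappa .
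\end{equation}

We now use the smoothed momentum equation. The function
\[
\Pi=4\tilde e-\mu c^2+\tau^{-1}\big(\widetilde{\rho^2}-\tilde\rho^2\big)
\]
is nonnegative, and
\[
\frac d{d\tau}\int\tilde jw=\int(\Pi w_v+\mu c^2)+\frac1\tau\int\tilde\rho^2w_v+\frac1\theta\int(\tilde\rho_v-\rho_v)w+\int\tilde s_1w .
\]
Since $w_v<1$, the first term is at most $4A+\cH/\tau$. By \eqref{eq:CS} and \eqref{eq:w}, for $\tau\in[\theta,2\theta]$,
\begin{gather*}
\frac1\theta\int|\tilde\rho_v-\rho_v||w|\lesssim\Big(\frac\Gamma\theta\Big)^{\frac12}\Big(A+\int\frac{\rho_v^2}\mu\Big)^{\frac12},\qquad\int|\tilde jw|\lesssim(\theta A\Gamma)^{\frac12},\\
\int|\tilde s_1w|\lesssim\|w\|_\infty A^{\frac12}\|r\|_2+\Big(\int\mu w^2\Big)^{\frac12}\|r_v\|_2\lesssim\theta^{-\frac14}\|r\|_2+\theta^{\frac12}\|r_v\|_2 .
\end{gather*}
We insert \eqref{eq:press}, multiply by $\chi$ and integrate in $\tau$. Since $\int\chi\,d\tau/\tau=1$, Lemma \ref{lem:high} yields
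\[
\Xi\le\Gamma+Cd+C(d\,\Gamma)^{\frac12}\le\tfrac32\Gamma+C'd .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:line}}

\begin{proof}[Proof of (b)]
Let $\tau_1\to0$ in Lemma \ref{lem:low}. Since $\Gamma(\theta)\ge\Gamma(2\theta)-d$, we obtain $\Gamma(2\theta)\le C_0d$ for some $C_0>1$. Equivalently,
\[
\Gamma(\theta)\le(1-C_0^{-1})\,\Gamma(2\theta)+\theta^\kappa .
\]
Iteration gives $\Gamma(\theta)\lesssim\theta^\delta$ for some $\delta\in(0,\kappa)$. Lemma \ref{lem:low} with $\tau_1=\theta$ then gives $\theta A(\theta)\lesssim\theta^\delta$.
\end{proof}

\begin{proof}[Proof of (c)]
Let $\gamma=\exp(\tau\partial_v^2)q$, which amounts to testing $a$ against Gaussian wave packets. By (a) and (b), $\|\gamma\|_4\lesssim1$ and $\|\gamma-q\|_2\lesssim\tau^{\delta/2}$. Moreover $i\gamma_\tau=\tau^{-1}|\gamma|^2\gamma+R_1+R_2$, where
\begin{align*}
R_1&=(i-1)\gamma_{vv}+\exp(\tau\partial_v^2)r,\\
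\tau R_2&=\big(\exp(\tau\partial_v^2)-1\big)(|q|^2q)+|q|^2q-|\gamma|^2\gamma .
\end{align*}
These remainders satisfy
\[
\|R_1\|_2\lesssim\tau^{\frac\delta2-1}+\|r\|_2,\qquad\tau\|R_2\|_1\lesssim\|q\|_4^2\big(\tau^{\frac12}\|q_v\|_2+\|q-\gamma\|_2\big)\lesssim\tau^{\frac\delta2}.
\]
By Fubini's theorem, $\int_0^1\tau^{-\delta/4}|R_1+R_2|\,d\tau<\infty$ for almost every $v$. Fix such a $v$. Since $|\partial_\tau|\gamma||\le|R_1+R_2|$, we have $|\gamma|=\gamma_0+O_v(\tau^{\delta/4})$ for some $\gamma_0(v)\ge0$. Then $e^{i\gamma_0^2\log\tau}\gamma$ has an integrable derivative in $\tau$. It converges to some $q_0(v)$ with $|q_0|=\gamma_0$.

The $L^4$ bound upgrades this to convergence in $L^2_{loc}$, and the same holds with $q$ in place of $\gamma$. The bound on $\|vq\|_2$ gives convergence in $L^2$.
\end{proof}

\section{Asymptotic Completeness}\label{sec:complete}

We return to the solution $u=a\phi+\eta$ of $\cL u=|u|^2u$.

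\begin{proof}[Proof of Theorem \ref{thm:main} (a)]
Proposition \ref{prop:line} (a) gives $\|a(t)\|_4\lesssim t^{-1/4}$. Since $u_0\in L^{4/3}$, the estimate \eqref{eq:disp} and Proposition \ref{prop:energy} give
\[
\|\eta(t)\|_4\lesssim t^{-\frac34}+\int_0^t(t-s)^{-\frac34}\|u(s)\|_4^3\,ds\lesssim t^{-\frac12+}.
\]
This proves the first bound in \eqref{eq:decay}.

For the second bound we use \eqref{eq:zeta}. Since
\[
b_l=Da\,\overline{a^l}+a\,\overline{(Da)^l}-\frac{il}{2t}\,a\,\overline{a^l},
\]
we have $\|b_l\|_2\lesssim t^{-\frac56+}$. Then \eqref{eq:sigma43} gives $\|\sigma\|_{4/3}\lesssim\langle t\rangle^{-\frac{13}{12}+}$. We also have $\|f\|_4\lesssim\|a\|_{12}^3\lesssim t^{-\frac{11}{12}+}$ and $\|\cN\|_{4/3}\lesssim\|u\|_4^2\|\eta\|_4$. Duhamel's formula for $\zeta$ now shows that, for $t\ge1$,
\[
\|\eta(t)\|_4\lesssim t^{-\frac34}+\int_0^t(t-s)^{-\frac34}\langle s\rangle^{-\frac12}\|\eta(s)\|_4\,ds .
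\]
One application of this inequality improves $t^{-\frac12+}$ to $t^{-\frac34+}$. A second application gives $t^{-\frac34}$.
\end{proof}

To obtain convergence in $H^1$, we need to know that no energy escapes to high frequencies in $x$.

\begin{lemma}\label{lem:tight}
We have $\displaystyle\lim_{N\to\infty}\limsup_{t\to\infty}\|\mathbf 1_{|\xi|>N}\,\xi\,\hat u(t)\|_2=0$.
\end{lemma}

\begin{proof}
Let $m_R(v)=(|v|-R)_+$. By \eqref{eq:cons},
\[
\frac d{dt}\|m_R(x/t)u\|_2^2=\frac2t\int(m_R^2)'(x/t)\,\im(\bar uDu)\,dz\le\frac4t\|m_R(x/t)u\|_2\|Du\|_2 .
\]
Hence $\|m_R(x/t)u(t)\|_2\le\|m_R(x/t_0)u(t_0)\|_2+O(t_0^{-\frac12+})$ for $t\ge t_0$. Choosing first $t_0$ and then $R$, we see that $\limsup_{t\to\infty}\|m_R(x/t)u(t)\|_2\to0$ as $R\to\infty$.

Now write $v=c_R(v)+\operatorname{sgn}(v)m_R(v)$, so that
\[
\partial_xu=Du+\tfrac i2c_R(x/t)u+\tfrac i2\operatorname{sgn}(x)m_R(x/t)u .
\]
The first term tends to zero in $L^2$, the second is $O(R)$ in $H^1$, and the third is small in $L^2$ for large $R$ and $t$.
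\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (b)]
Taking the Fourier transform of \eqref{eq:profile} gives
\[
e^{it\xi^2}\hat a(t,\xi)=\sqrt{2i/g}\;\big(e^{i\tau\partial_v^2}\bar q\big)(\tau,2\xi).
\]
By Proposition \ref{prop:line} (b), $\|(e^{i\tau\partial_v^2}-1)\bar q\|_2\lesssim\tau^{1/2}\|q_v\|_2\to0$. Define $\hat a_+(\xi)=\sqrt{2i/g}\;\overline{q_0(2\xi)}$. By Proposition \ref{prop:line} (c),
\[
e^{it\xi^2+\frac{ig}2|\hat a_+|^2\log t}\,\hat a(t)\longrightarrow\hat a_+\quad\text{in }L^2 .
\]
Lemma \ref{lem:tight} shows that this convergence also holds with the weight $\langle\xi\rangle$. In the same way, it upgrades Proposition \ref{prop:rad} to $U(-t)\eta(t)\to\eta_+$ in $H^1(\R^3)$.

It remains to replace the linear flow of $\eta_+$ by a free one. By the completeness of the wave operators for short range potentials \cite{Ag}, the strong limit $\Omega=\lim_{t\to\infty}e^{-it\Delta_y}e^{-itH}P$ exists on $L^2(\R^2)$. It is isometric on the range of $P$, and it intertwines $H$ with $-\Delta_y$. Let $u_+=\Omega\eta_+$. Since these operators commute with $\partial_x$, we have $e^{-it\Delta_y}e^{-itH}\eta_+\to u_+$ in $H^1_xL^2_y$. Furthermore, by \eqref{eq:loc} and density,
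\[
\|\nabla_ye^{-itH}\eta_+\|_2^2=\langle H\eta_+,\eta_+\rangle-\int V|e^{-itH}\eta_+|^2dz\longrightarrow\langle H\eta_+,\eta_+\rangle=\|\nabla_yu_+\|_2^2 .
\]
Hence the convergence holds in $H^1(\R^3)$. Restoring the factor $e^{i\omega t}$, we obtain \eqref{eq:asymp}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The mass and the quadratic part of the energy split orthogonally between $a\phi$ and $\eta$. The two identities follow by letting $t\to\infty$. For a Schwartz function $h\ne0$, the data $u_0=\lambda^{1/2}h(\lambda x)\phi(y)$ have mass $\|h\|_2^2$, and their energy tends to $-\omega\|h\|_2^2$ as $\lambda\to0$.

Let $a_+\ne0$. Since $\|xa\|_2\lesssim t$, for large $t$ a fixed part of the mass of $a$ lies in $|x|\lesssim t$. This gives $\|u\|_4\gtrsim\|a\|_4\gtrsim t^{-1/4}$. If $u$ were asymptotic to a linear solution, then $e^{-is|\hat a_+|^2}\hat a_+$ would converge in $L^2$ as $s\to\infty$. Comparing $s$ with $s+s_0$, we would find $e^{-is_0|\hat a_+|^2}\hat a_+=\hat a_+$ for all $s_0$, and so $a_+=0$.
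\end{proof}

\section{Additional Estimates}\label{sec:add}

We use two known results. Suppose that $V$ is real, that $|V(y)|\lesssim\langle y\rangle^{-3-\varepsilon}$ on $\R^2$, and that zero is a regular point of $H$. Let $P_{ac}$ be the projection onto the absolutely continuous subspace. Then Schlag \cite{Sc} proved that
\begin{equation}\label{eq:schlag}
\|e^{-itH}P_{ac}\|_{L^1\to L^\infty}\lesssim|t|^{-1},
\end{equation}
and Erdo\u gan and Green \cite{EG} proved that, with $w(y)=\log^2(2+|y|)$ and $|t|>2$,
\[
\|w^{-1}e^{-itH}P_{ac}\,w^{-1}\|_{L^1\to L^\infty}\lesssim|t|^{-1}(\log|t|)^{-2}.
\]
Under Hypothesis \ref{hyp} we have $P_{ac}=P$ \cite{Ag}. Combining these bounds with the free flow in $x$, we obtain
\begin{gather}
\|U(t)P\|_{L^1\to L^\infty}\lesssim|t|^{-\frac32},\qquad\|U(t)P\|_{L^{4/3}\to L^4}\lesssim|t|^{-\frac34},\label{eq:disp}\\
\|U(t)P\|_{L^2_+\to L^2_-}\lesssim\langle t\rangle^{-1}\big(\log(2+|t|)\big)^{-2}.\label{eq:loc}
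\end{gather}

\begin{lemma}\label{lem:str}
Let $h=Ph$ solve $\cL h=P\cG$ on $I=[t_0,t_1]$. Then, uniformly in $I$,
\[
\|h\|_{S(I)}\lesssim\|h(t_0)\|_2+\|\cG\|_{N(I)},\qquad\|h^*\|_{S(I)}\lesssim\|h^*(t_0)\|_2+\|\cG^*\|_{N(I)} .
\]
\end{lemma}

\begin{proof}
The Strichartz estimates follow from \eqref{eq:disp} by \cite{KT}. The right side of \eqref{eq:loc} is integrable. Young's inequality therefore gives the bound from $L^2L^2_+$ to $L^2L^2_-$, both for the retarded integral and for the integral over all times. By the $TT^*$ argument, $U(t)P$ maps $L^2$ to $L^2_tL^2_-$. The remaining cases follow from duality and the Christ--Kiselev lemma \cite{CK}, since $\frac85<2<\frac83$. This proves the first estimate.

For $\partial\in\{\partial_{y_1},\partial_{y_2}\}$, with inner products taken in $y$, we have
\begin{equation}\label{eq:dy}
\cL(P\partial h)=P\big(\partial\cG-\langle\cG,\phi\rangle\partial\phi+(\partial V)h\big),\qquad\partial h=P\partial h-\langle h,\partial\phi\rangle\phi .
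\end{equation}
The rank one operators are bounded on all the spaces involved, and $\|(\partial V)h\|_{L^2_+}\lesssim\|h\|_{L^2_-}$. The second estimate therefore follows from the first.
\end{proof}

The last lemma quantifies how the effect of a source decays with time.

\begin{lemma}\label{lem:delay}
Let $h=Ph$ solve $\cL h=P\cG$ on $[0,\infty)$, with $\langle y\rangle h^*(0)\in L^2$. Suppose that $\cG^*\lesssim F+G$, where $F\in L^2L^2_+$ and $G\in L^{8/5}L^{4/3}\cap L^{4/3}L^1$ are nonnegative. Put
\[
\nu_T=\|F\|_{L^2(I_T;L^2_+)}+\|G\|_{L^{8/5}(I_T;L^{4/3})}.
\]
Then for every $\beta\in(0,\frac12)$, with a constant depending on the norms of $h(0)$, $F$ and $G$ above,
\[
Z_T(h^*)+X_T(h^*)^2\lesssim T^{-\beta}+\sum_{T'\le T}(T'/T)^\beta\,\nu_{T'} .
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:delay0}
Z_T(h)+X_T(h)^2\lesssim\varsigma_T:=T^{-\frac12}\log(2T)+\sum_{T'\le T}(T'/T)^{\frac12}\nu_{T'} .
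\end{equation}
By Lemma \ref{lem:str} we may assume that $T\ge2$. Split $\cG=\cG_1+\cG_2$ with $|\cG_1|\lesssim F$ and $|\cG_2|\lesssim G$. On $I_T$ write $h=h_1+h_2$, where
\[
h_1(t)=U(t)P\big(\mathbf 1_{|y|\le T}h(0)\big)-i\int_0^{T/2}U(t-s)P\cG(s)\,ds .
\]
Lemma \ref{lem:str} gives $\|h_1\|_{L^\infty L^2}\lesssim1$ and $\|h_2\|_{S(I_T)}\lesssim T^{-1}+\nu_{T/2}+\nu_T\lesssim\varsigma_T$. Since $\varsigma_T$ is bounded, $h_2$ satisfies \eqref{eq:delay0}.

For $h_1$ we claim that
\begin{equation}\label{eq:far}
\|h_1\|_{L^\infty(I_T;L^\infty_yL^2_x)}+\|h_1\|_{L^4(I_T;L^\infty)}\lesssim T^{-\frac12}\varsigma_T .
\end{equation}
Here $t-s\ge T/2$, so the kernel of $e^{-i(t-s)H}P$ is $O(T^{-1})$ by \eqref{eq:schlag}. The flow $e^{it\partial_x^2}$ maps $L^2_x$ to $L^\infty_tL^2_x\cap L^4_tL^\infty_x$. By Minkowski's inequality, the initial data and $\cG_1$ therefore contribute at most a constant times
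\[
T^{-1}\Big(\|\mathbf 1_{|y|\le T}h(0)\|_{L^1_yL^2_x}+\int_0^{T/2}\|F\|_{L^1_yL^2_x}\,ds\Big)\lesssim T^{-1}\Big(\log(2T)+\sum_{T'\le T}(T')^{\frac12}\nu_{T'}\Big).
\]
For fixed $(t,y)$, the contribution of $\cG_2$ has the form $\int_0^{T/2}e^{i(t-s)\partial_x^2}G_{t,y}(s)\,ds$, with $\|G_{t,y}(s)\|_{L^1_x}\lesssim T^{-1}\|G(s)\|_1$. By the dual Strichartz estimate on the line, its $L^2_x$ norm is $O(T^{-1}\|G\|_{L^{4/3}L^1})$. By \eqref{eq:disp} and H\"older's inequality its $L^\infty$ norm is $O(T^{-5/4})$, and so its norm in $L^4(I_T;L^\infty)$ is $O(T^{-1})$. This proves \eqref{eq:far}.

From \eqref{eq:far} we get $Z_T(h_1)\lesssim\varsigma_T$ and
\[
X_T(h_1)^2\le\|h_1\|_{L^\infty L^2}\|h_1\|_{L^{4/3}(I_T;L^\infty)}\lesssim T^{\frac12}\|h_1\|_{L^4(I_T;L^\infty)}\lesssim\varsigma_T .
\]
Thus \eqref{eq:delay0} holds. Its proof did not use derivatives of $h(0)$ or $\cG$. We may therefore apply it to $P\partial h$ through \eqref{eq:dy}, with $\nu_T+Z_T(h)$ in place of $\nu_T$. This costs only logarithmic factors, which are absorbed by taking $\beta<\frac12$.
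\end{proof}

\end{document}
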